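\documentclass[12pt]{article}
\usepackage{latexsym,amssymb,amsmath}
\title{Covering the torus by fractional Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\a{\alpha}
\def\eps{\varepsilon}
\newcommand{\E}{{\sf E}}
\renewcommand{\P}{{\sf P}}
\newcommand{\F}{{\cal F}}
\newcommand{\Leb}{{\cal L}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\dv}{{\rm div}\,}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\qed}{$\Box$\medskip}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\allowdisplaybreaks

\begin{document}
\maketitle

\begin{abstract}
\noindent We find the asymptotic time $\tau(\eps)$ that index-$\a$ fractional Brownian motion $X:\R^N\to\R^d$, reduced modulo $\Z^d$, needs to come within $\eps$ of every point of the torus. In the critical dimension $N=\a d$,
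$$\lim_{\eps\to0}\frac{\tau(\eps)}{\log^2(1/\eps)}=\frac{d^2v_N}{2(2\pi)^{d/2}}\quad\mbox{a.s.},$$
where $v_N$ is the volume of the unit ball of $\R^N$, and we also identify the constant when $N<\a d$. We then determine, for all $N,d$ and $\a$, the order of the $\infty$-Wasserstein distance between the occupation measure and Lebesgue measure. This answers a question of Huesmann, Mattesini and Trevisan.
\end{abstract}

\section{Introduction}

The time $\tau(\eps)$ taken by Brownian motion to become $\eps$-dense in the torus $\T^d$ is well understood. For $d\ge3$ it is asymptotic to a constant multiple of $\eps^{2-d}\log(1/\eps)$, see Dembo, Peres and Rosen \cite{DPR}. The critical case $d=2$ is much harder, because the hitting times of different discs are strongly correlated. There Dembo, Peres, Rosen and Zeitouni \cite{DPRZ} proved that
\be
\tau(\eps)\sim\frac2\pi\log^2(1/\eps),\label{dprz}
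\ee
and so settled a conjecture of Aldous. Belius and Kistler \cite{BK} found the second order term, and Dembo, Rosen and Zeitouni \cite{DRZ} recently obtained the limit law. These proofs decompose the path into excursions by the strong Markov property.

No such decomposition is available for index-$\a$ fractional Brownian motion $X:\R^N\to\R^d$. In the critical dimension $N=\a d$, the time spent in a single ball has been studied by K\^ono \cite{Ko}, Talagrand \cite{Ta} and Hakiki, Lee and Xiao \cite{HLX}. The closest work on the torus is that of Huesmann, Mattesini and Trevisan \cite{HMT}. For $N=1$ and $p<\infty$ they showed that the $p$-Wasserstein distance between the normalized occupation measure at time $T$ and Lebesgue measure has order
$$T^{-1/2},\qquad (\log T/T)^{1/2}\qquad\mbox{or}\qquad T^{-1/(d-1/\a)}$$
according as $d-1/\a$ is less than, equal to or greater than $2$. The third of their open questions concerns the case $p=\infty$ and the related problem of the cover time.

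We solve both problems, for every $N$. The cover time is found with its exact constant, and the $\infty$-Wasserstein distance is shown to be comparable to the larger of $T^{-1/2}$ and the radius of the largest unvisited ball. In particular, in the borderline dimension $d=2+1/\a$ the rate for $p=\infty$ is the same as for finite $p$. This contrasts with $n$ independent points in their borderline dimension $2$, where $p=\infty$ costs an extra factor $(\log n)^{1/4}$, see Leighton and Shor \cite{LS}. We know of no earlier proof of our borderline rate even for Brownian motion on $\T^4$.

Our starting point is the method of Falconer and Xiao \cite{FX} for generalized dimensions of image measures. They use strong local nondeterminism to bound the probability that $n$ points are all mapped into a small ball by a `multipotential' kernel, with one factor for each join of the points in a hierarchy of cubes, and they choose among translates of the hierarchy to control its boundaries. (For Lebesgue measure, related moment bounds appear in \cite{HLX,Ta,Xi}.) We apply such bounds to the fine scales of $X$, conditionally on the coarse scales. When $N=\a d$ and only $\Delta$ scales are added, each join costs a factor of order $\Delta$. A Laplace transform with parameter much smaller than $1/\Delta$ is therefore determined by the terms with at most one join, which can be evaluated. It follows that the square root of the conditional occupation density behaves, as the scale decreases, like a branching random walk. For Brownian motion this picture is familiar from \cite{BK,DPRZ}, where it is derived from excursion counts.

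Section 3 separates the scales and Section 4 contains the integral estimates. In Section 5 we construct the vector fields that transport the occupation measure. In the borderline dimension we make each new scale almost orthogonal to the sum of the earlier ones, an idea taken from Uchiyama's work on BMO \cite{Uc}. The proofs are completed in Section 6.

\section{Main definitions and results}

Let $0<\a<1$ and let $X:\R^N\to\R^d$ be {\it index-$\a$ fractional Brownian motion}. Thus $X$ is a continuous centered Gaussian field with $X(0)=0$, whose coordinates are independent and satisfy $\E(X^i(t+h)-X^i(t))^2=|h|^{2\a}$. We also regard $X$ as a map into $\T^d=\R^d/\Z^d$. Write $\Leb$ for Lebesgue measure on $\R^d$ or $\T^d$, and put
$$\beta=d-N/\a,\qquad D=D_T=[0,T^{1/N}]^N.$$
The {\it $\eps$-cover time} is
$$\tau(\eps)=\inf\{T:\ \dist(x,X(D_T))\le\eps\mbox{ for all }x\in\T^d\}.$$
For compact $F\subseteq\R^N$ let $S(F)=\E\,\Leb(X(F)+B(0,1))$, the volume being taken in $\R^d$. As $S$ is monotone, subadditive and translation invariant, we may define the {\it sausage constant}
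$$c_*=\lim_{R\to\infty}R^{-N}S([0,R]^N)=\inf_{R>0}R^{-N}S([0,R]^N)<\infty.$$

\begin{theo}\label{cover}
The following hold almost surely.
\begin{itemize}
\item[(i)] If $\beta=0$, then $\displaystyle\lim_{\eps\to0}\frac{\tau(\eps)}{\log^2(1/\eps)}=\frac{d^2v_N}{2(2\pi)^{d/2}}$.
\item[(ii)] If $\beta>0$, then $c_*>0$ and $\displaystyle\lim_{\eps\to0}\frac{\eps^\beta\tau(\eps)}{\log(1/\eps)}=\frac d{c_*}$.
\item[(iii)] If $\beta<0$, then $\tau(0)<\infty$.
\end{itemize}
\end{theo}

For $N=1$ and $\a=\frac12$ we recover (\ref{dprz}) and the result of \cite{DPR}. Part (iii) follows at once from a theorem of Pitt \cite{Pi} and is included for completeness.

Let $\mu_T(A)=T^{-1}\int_D1_A(X(t))\,dt$ for Borel $A\subseteq\T^d$. The {\it $\infty$-Wasserstein distance} $W_\infty(\mu_T,\Leb)$ is the least $r$ such that some coupling of $\mu_T$ and $\Leb$ is carried by pairs of points at distance at most $r$.

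\begin{theo}\label{wass}
As $T\to\infty$, with implied constants depending only on $N,d,\a$,
$$\E\,W_\infty(\mu_T,\Leb)\asymp\begin{cases}T^{-1/2}&\mbox{if }\beta<2,\\ (\log T/T)^{1/\beta}&\mbox{if }\beta\ge2.\end{cases}$$
\end{theo}

For processes, the two most delicate cases read as follows.

\begin{cor}[One-parameter fractional Brownian motion]
Let $N=1$. If $\a=1/d$, then $\tau(\eps)\sim d^2(2\pi)^{-d/2}\log^2(1/\eps)$ almost surely. If $\a=1/(d-2)$, then $\E\,W_\infty(\mu_T,\Leb)\asymp(\log T/T)^{1/2}$.
\end{cor}

\section{Separation of scales}

In this section we represent $X$ as a superposition of fields with finite range of dependence, by a white noise construction that is standard for log-correlated fields. Throughout, $c$ and $C$ are positive constants which may change from line to line.

Fix a smooth radial $g\ge0$ supported in $B(0,\frac12)\subseteq\R^N$, normalized so that $K=g*g$ satisfies $2\int_\R e^{-2\a v}(K(0)-K(e^vh))\,dv=|h|^{2\a}$. Let $W$ be $\R^d$-valued white noise on $\R\times\R^N$, and let $\F_s$ be generated by its restriction to $(-\infty,s]\times\R^N$. For $0\le s\le u\le\infty$ put
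\begin{align*}
X_0(t)&=\int_{-\infty}^0\int e^{(N/2-\a)v}\big(g(e^v(t-y))-g(-e^vy)\big)W(dv,dy),\\
Y_{s,u}(t)&=\int_s^u\int e^{(N/2-\a)v}g(e^v(t-y))\,W(dv,dy),
\end{align*}
and let $X_s=X_0+Y_{0,s}$ and $Y=Y_{0,\infty}$. Then $X_\infty-X_\infty(0)$ is fractional Brownian motion. Our theorems are unaffected by translating the image, so from now on $X=X_\infty$. The following properties are read off from the covariances, with $\sigma^2=K(0)/2\a$.
\begin{itemize}
\item[{\bf(D1)}] $Y_{s,u}$ is stationary and independent of $\F_s$, and its restrictions to sets at mutual distances at least $e^{-s}$ are independent. The coordinates of $Y_{s,\infty}(t)$ have variance $\sigma^2e^{-2\a s}$.
\item[{\bf(D2)}] $e^{\a s}Y_{s,s+u}(e^{-s}\,\cdot)$ has the law of $Y_{0,u}$, and $e^{(\a-1)s}\nabla X_s(e^{-s}\,\cdot)$ has the law of the continuous stationary field $\nabla X_0$.
\item[{\bf(D3)}] The average and the difference of $Y(t)$ and $Y(t+h)$ are independent, with coordinate variances $\sigma^2-V(h)/4$ and $V(h)$, where
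$$2\sigma^2\min\{|h|,1\}^{2\a}\le V(h)\le2\sigma^2,\qquad V(h)=|h|^{2\a}-O(|h|^2).$$
\end{itemize}

Given a lattice $\Lambda=\lambda\Z^d$ with $\lambda\ge1$, let $p_s$ be the $\Lambda$-periodization of the density of $Y_{s,\infty}(0)$, so that $p_s\le Ce^{\a ds}$. Taking $\Lambda=\Z^d$, define the {\it conditional occupation density}
$$\ell_s(x)=\int_Dp_s(X_s(t)-x)\,dt,\qquad x\in\T^d.$$
This is the density of $\E(T\mu_T\,|\,\F_s)$, and $\int\ell_s\,d\Leb=T$.

\begin{lem}\label{flat}
$\E\sup_x|\ell_0(x)/T-1|\le CT^{-1/2}$.
\end{lem}
\pf For $m\ne0$ the $m$th Fourier coefficient of $\ell_0/T$ is $e^{-2\pi^2\sigma^2|m|^2}$ times $T^{-1}\int_De^{-2\pi im\cdot X_0(t)}dt$. The latter has second moment at most $T^{-1}\int\exp(-2\pi^2(|h|^{2\a}-V(h)))\,dh\le C/T$. Now sum over $m$. \qed

Let $L$ be a large parameter, and write $O_*$ for any quantity that is $O(e^{-cL^2})$. Multiplying $O_*$ by $e^{CL}$ again gives $O_*$. Treating separately the lattice points within $L$ of $z$ gives, uniformly in $\Lambda$,
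\be
p_0(z')=\big(1+O(L|z-z'|)\big)p_0(z)+O_*\qquad\mbox{if }|z-z'|\le1/L.\label{harnack}
\ee
The supremum of a continuous Gaussian field over a unit cube has Gaussian tails. So by {\bf(D2)} and a union bound, for each $0\le s\le2L$ and each cube of side at most $e^{CL}$, with probability $1-O_*$ we have throughout the cube
\be
\|\nabla X_s\|\le Le^{(1-\a)s},\qquad|Y_{s,\infty}|\le\tfrac18Le^{-\a s}.\label{good}
\ee

Let $\Delta$ be the least multiple of $\log2$ exceeding $L^{1/10}$. A {\it level} is a multiple of $\Delta$ in $[0,2L]$. When studying cover times we take $D$ to have integer side at most $e^{CL}$, so that $D$ is a union of $e^{-s}$-mesh cubes for every level $s$. Let $G_s\in\F_s$ be the event that the first bound in (\ref{good}) holds on $D$, and let $G$ be the event that both hold on $D$ at all levels. Then $\P(G)=1-O_*$.

Call a subset of $\T^d$ {\it $s$-separated} if its points are at least $L^2e^{-\a s}$ apart. Let $D_s(x)$ be the union of the $e^{-s}$-mesh cubes of $D$ that contain some $t$ with $\dist(X_s(t),x)\le Le^{-\a s}$. The next lemma is our substitute for the Markov property.

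\begin{lem}\label{local}
Let $s$ be a level and let $L$ be large.
\begin{itemize}
\item[(i)] On $G_s$, as $x$ runs over an $s$-separated set, the restrictions of $Y_{s,u}$ to the sets $D_s(x)$ are conditionally independent given $\F_s$.
\item[(ii)] On $G$, if $t\in D\setminus D_s(x)$ and $u\ge s$ is a level or $\infty$, then $\dist(X_u(t),x)\ge\frac12Le^{-\a s}$.
\item[(iii)] For $0<\delta<1$, the set $\{x:\ell_s(x)\le(1+\delta)T\}$ has an $s$-separated subset with at least $c\delta L^{-2d}e^{\a ds}$ points.
\end{itemize}
\end{lem}
\pf If $D_s(x)$ and $D_s(x')$ are within $e^{-s}$ of each other, then on $G_s$ we have $\dist(x,x')\le(2\sqrt N+3)Le^{-\a s}$. So (i) follows from {\bf(D1)}. Part (ii) follows from (\ref{good}). The set in (iii) has measure at least $\delta/2$ by Markov's inequality, so any maximal $s$-separated subset will do. \qed

\section{Integral estimates}

This section concerns the field $f+Y_{0,u}$, where $0<u\le\infty$ and $f:\R^N\to\R^d$ is deterministic and continuous. All estimates are uniform in $\Lambda$ and in the admissible $f$. For a bounded $\Lambda$-periodic Borel function $\phi$ and a bounded Borel set $E$ put
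$$\xi_E(\phi)=\int_E\phi(f(t)+Y_{0,u}(t))\,dt,\qquad w(E)=\int_Ep_0(f(t))\,dt.$$
With $v=\min\{u,\log^+(1/\delta)\}$, define
$$m_\phi(\delta)=\sup_z\E|\phi(z+Y_{v,u}(0))|,\qquad[\phi]=\int_{|h|\le\sqrt N}m_\phi(|h|)\,dh.$$
Note that $m_\phi$ is non-increasing. We begin with our form of the multipotential estimate of \cite[Section 5]{FX}.

\begin{prop}\label{multi}
Let $\phi_1,\ldots,\phi_n\ge0$ and $\delta_i=\min_{l<i}|t_i-t_l|$. Then
\be
\E\prod_{i=1}^n\phi_i(f(t_i)+Y_{0,u}(t_i))\le\E\phi_1(f(t_1)+Y_{0,u}(t_1))\prod_{i=2}^nm_{\phi_i}(\delta_i).\label{kernel}
\ee
If $E$ lies in a cube of side $M\ge1$, then
\be
\E\prod_{i=1}^n\xi_E(\phi_i)\le(n-1)!\;\E\xi_E(\phi_1)\prod_{i=2}^n\big(M^N[\phi_i]\big).\label{moments}
\ee
\end{prop}
\pf Let $v=\min\{u,\log^+(1/\delta_n)\}$. By {\bf(D1)}, $Y_{v,u}(t_n)$ is independent of the family consisting of $Y_{0,v}(t_n)$ and the $Y_{0,u}(t_l)$ with $l<n$. Given this family, the last factor in (\ref{kernel}) has mean at most $m_{\phi_n}(\delta_n)$, so (\ref{kernel}) follows by induction. Since $m_\phi(\delta_i)\le\sum_{l<i}m_\phi(|t_i-t_l|)$, its integral over $t_i\in E$ is at most $(i-1)M^N[\phi]$. Integrating over $t_n,\ldots,t_1$ in turn gives (\ref{moments}). \qed

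Cut $E$ into pieces $Q$ by the unit mesh, and sort the pieces into $2^N$ classes by the parities of their coordinates. Within a class the $\xi_Q=\xi_Q(\phi)$ are independent. H\"older's inequality and $\log y\le y-1$ give
\be
\log\E e^{\xi_E-\E\xi_E}\le\sum_Q\sum_{n\ge2}\frac{2^{nN}}{n!}\E|\xi_Q|^n.\label{colour}
\ee
Hence, by (\ref{moments}),
\be
\log\E e^{\theta(\xi_E-\E\xi_E)}\le C\theta^2[\phi]\,\E\xi_E(|\phi|)\qquad\mbox{if }|\theta|[\phi]\le c.\label{crude}
\ee

In the critical dimension we need the exact constant in (\ref{crude}). For the rest of the section $f$ is $L$-Lipschitz, $o(1)$ refers to $L\to\infty$, and
$$\kappa=\tfrac12Nv_N(2\pi)^{-d/2}.$$

\begin{prop}\label{step}
Let $\beta=0$, $u=\Delta$ and $\phi=p_\Delta$, so that $\E\xi_E=w(E)$. Uniformly over $|\theta|\le L^{-1/5}$ and unions $E$ of at most $e^{CL}$ unit mesh cubes,
\be
\psi_E(\theta):=\log\E e^{\theta(\xi_E-w(E))}=(\kappa+o(1))\Delta\theta^2w(E)+O_*.\label{onestep}
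\ee
\end{prop}
\pf For $\delta\le1$ we have $m_\phi(\delta)\le C\max\{\delta,e^{-\Delta}\}^{-N}$, so $[\phi]\le C\Delta$. Let $M=\lceil\log L\rceil$, and suppose first that $E$ lies in a cube of side $M$.

Let $\Phi(t,t+h)$ be the left side of (\ref{kernel}) for the two points $t,t+h$, and let $\delta=L^{-4/(\a(1-\a))}$. Suppose that $e^{-\Delta}\le|h|\le\delta$. By {\bf(D1)}, $\Phi$ is the joint density of $Y(t),Y(t+h)$, evaluated at $(f(t)+z,f(t+h)+z')$ and summed over $z,z'\in\Lambda$. We compute it by {\bf(D3)}, noting that
$$V(h)=(1+O(L^{-8}))|h|^{2\a}=O(L^{-8}),\qquad|f(t+h)-f(t)|^2/V(h)=O(L^{-6}).$$
The terms with $z\ne z'$ or $|f(t)+z|>L$ sum to $O_*$, and the others give
$$\Phi(t,t+h)=(1+o(1))(2\pi)^{-d/2}|h|^{-N}p_0(f(t))+O_*.$$
The integral of this over $e^{-\Delta}\le|h|\le\delta$ is $(2\kappa+o(1))\Delta p_0(f(t))+O_*$. By (\ref{kernel}), all other $h$ with $t+h\in E$ contribute at most $C(\log L+M^N)p_0(f(t))$. By (\ref{harnack}), $p_0\circ f$ is constant on cubes of side about $L^{-3}$, up to a factor $1+o(1)$ and an error $O_*$. So the points within $\delta$ of a face of the unit mesh carry weight $o(1)w(E)+O_*$. Therefore
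$$\E\xi_E^2=(2\kappa+o(1))\Delta w(E)+O_*.$$
For $|\theta|\le2L^{-1/5}$, (\ref{moments}) bounds the terms of order at least three in the series for $\E e^{\theta\xi_E}$ by $C|\theta|^3(M^N\Delta)^2w(E)=o(1)\Delta\theta^2w(E)$. As $w(E)\le CM^N=o(\Delta)$, taking logarithms gives (\ref{onestep}) for such $E$ and $\theta$.

For general $E$ we choose among translates of a coarser mesh. For $0\le j<M$ consider the unit cubes of $E$ having some coordinate congruent to $j$ modulo $M$. For some $j$ their union $E''$ has $w(E'')\le Nw(E)/M$. The remainder $E'$ consists of blocks of the kind just treated, at mutual distances at least $1$. So (\ref{onestep}) holds for $E'$ by independence, while $\psi_{E''}(\theta)\le C\Delta\theta^2w(E)/M$ for $|\theta|\le c/\Delta$ by (\ref{crude}). H\"older's inequality with exponents $p=1+M^{-1/2}$ and $q=1+M^{1/2}$ gives
$$p\,\psi_{E'}(\theta/p)-\tfrac pq\psi_{E''}(-q\theta/p)\le\psi_E(\theta)\le\tfrac1p\psi_{E'}(p\theta)+\tfrac1q\psi_{E''}(q\theta).$$
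Since $p\to1$ and $q/M\to0$, the result follows. \qed

We turn to hitting probabilities. Let $r=e^{-\a v}$, where $\Delta\le v\le L$, and let $H(E)$ be the event that $\dist(f(t)+Y(t),\Lambda)\le r$ for some $t\in E$.

\begin{lem}\label{smallset}
For a fixed non-empty compact $F\subseteq\R^N$, uniformly in $t$ and $v$,
$$\P\big(H(t+e^{-v}F)\big)=(S(F)+o(1))\,r^dp_0(f(t))+O_*.$$
\end{lem}
\pf Let $F'=t+e^{-v}F$, $Z=Y_{v/2,\infty}$ and $\eta=CLe^{-(1-\a)v/2}=o(1)$. By (\ref{good}), with probability $1-O_*$ we have $|Z|\le L^{-3}$ on $F'$, and each of $f$, $Y_{0,v/2}$ and $X_{v/2}$ differs on $F'$ from its value at $t$ by at most $\eta r$. Then $H(F')$ lies between the two events
$$-f(t)-Y_{0,v/2}(t)\in\Lambda+Z(F')+B(0,(1\pm2\eta)r).$$
The vector $Y_{0,v/2}(t)$ is independent of $Z$ and has coordinate variance $\sigma^2(1-r)$. As in (\ref{harnack}), the periodized density of the left side is $(1+o(1))p_0(f(t))+O_*$ on $B(0,L^{-2})$. On the same event of probability $1-O_*$, the volumes of $Z(F')+B(0,(1\pm2\eta)r)$ lie between those of $X(F')+B(0,(1\pm3\eta)r)$. By scaling and dominated convergence, these have mean $(S(F)+o(1))r^d$, with or without restriction to that event. \qed

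\begin{prop}\label{hit}
(i) For every unit cube $Q$, $\P(H(Q))\le(c_*+o(1))r^\beta w(Q)+O_*$.

\noindent(ii) If $\beta>0$, then $c_*>0$. If also $\Lambda=\Z^d$, then $\P(H(Q))\ge(c_*-o(1))r^\beta w(Q)$ for cubes $Q$ of any fixed side.
\end{prop}
\pf (i) Cut $Q$ into $\lceil e^v/M\rceil^N$ equal cubes and apply Lemma \ref{smallset} with $F=[0,M]^N$. As $r^de^{Nv}=r^\beta$, summing and using (\ref{harnack}) gives the bound with $M^{-N}S(F)$ in place of $c_*$. Let $M\to\infty$.

(ii) The unit balls about $X(y)$ and $X(y')$ overlap in mean volume at most $C|y-y'|^{-\a d}$, and $\a d>N$. So $S(F)\ge c\,\#F$ for all finite subsets $F$ of a sufficiently sparse lattice, whence $c_*>0$.

For integers $k,M$ let $F=[0,M)^N\cap k^{-1}\Z^N$. Pack $Q$ with mesh cubes $t+e^{-v}[0,M)^N$ and apply Bonferroni's inequality to the events $H(t+e^{-v}F)$. Now $p_0\asymp1$, so by Lemma \ref{smallset} their probabilities sum to $(M^{-N}S(F)+o(1))r^\beta w(Q)$. By (\ref{kernel}), the probabilities of their pairwise intersections sum to at most
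$$Cr^\beta M^{-N}\sum_{y\in F}\ \sum_{y'\in k^{-1}\Z^N\setminus F}|y-y'|^{-\a d}.$$
For fixed $k$, the coefficient of $r^\beta$ here tends to $0$ as $M\to\infty$.

It remains to compare $M^{-N}S(F)$ with $c_*$. Let $0<a<1$ and $\omega=\sup_{[0,1]^N}|X-X(0)|$. By scaling, $X([0,M]^N)+B(0,a)$ has mean volume at least $c_*a^\beta M^N$. Treating separately the cubes of side $1/k$ on which $X$ moves more than $1-a$ from its value at the corner, we get
$$c_*a^\beta\le M^{-N}S(F)+Ck^N\E\big[(1+\omega)^d;\ \omega>(1-a)k^\a\big].$$
The last term tends to $0$ as $k\to\infty$, since $\omega$ has Gaussian tails. Finally let $a\to1$. \qed

\section{Bounded vector fields}

This section provides the upper bound for Theorem \ref{wass}. Here $\Lambda=\Z^d$, $u=\infty$, $L=\log T$ and $\gamma=\max\{\beta,\frac12\}$. Let $r=2^{-J}$ be the least power of $2$ that is at least $T^{-1/2}$ if $\beta<2$, and at least $(C_0L/T)^{1/\beta}$ if $\beta\ge2$. The constant $C_0\ge1$ is fixed in Section 6. For large $T$ we have $Tr^\gamma\ge C_0L$ and $J\le CL$. We study the signed measure
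$$\nu=\mu_T-T^{-1}\ell_0\,\Leb,$$
which has total mass zero.

\begin{lem}\label{bern}
Let $\phi=\sum_j\phi_j$ be a finite sum of smooth real functions on $\T^d$. Put $P=\sum_j[\phi_j]$ and $I=\sum_{i\le j}[\phi_i]\|\phi_j\|_1$. If $P\le c$, then
$$\log\E e^{T\nu(\phi)}\le CT\min\Big\{I,\ PI+\sum_{m\in\Z^d}\frac{|\hat\phi(m)|^2}{(1+|m|)^{N/\a}}\Big\}.$$
\end{lem}
\pf Condition on $\F_0$ and take $f=X_0$, so that $T\nu(\phi)=\xi_D-\E\xi_D$. Expand $(\sum_j\xi_Q(|\phi_j|))^n$ and apply (\ref{moments}) to each term, placing the largest index first. This gives $\E|\xi_Q|^n\le Cn!P^{n-2}I$. For $n=2$ there is a second bound. By {\bf(D3)}, for $|h|\le\sqrt N$,
$${\rm Var}\big(m\cdot Y(t)+n\cdot Y(t+h)\big)\ge c|m+n|^2+c|h|^{2\a}(|m|^2+|n|^2),\qquad m,n\in\Z^d.$$
Expanding $\phi$ in its Fourier series and using $2|\hat\phi(m)\hat\phi(n)|\le|\hat\phi(m)|^2+|\hat\phi(n)|^2$, we obtain
$$\E\xi_Q^2\le C\sum_m|\hat\phi(m)|^2\int_{|h|\le\sqrt N}e^{-c|h|^{2\a}|m|^2}dh\le C\sum_m\frac{|\hat\phi(m)|^2}{(1+|m|)^{N/\a}}.$$
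Now use (\ref{colour}); there are at most $CT$ pieces $Q$. \qed

For a unit vector $e$ write $m'=m-(m\cdot e)e$. For $0\le k\le j$, a {\it field of type $(j,k)$} is a real function
$$F(y,e)=\sum_ma(2^{-j}m,2^{k-j}m',e)\,\hat\nu(m)\exp(2\pi im\cdot y),$$
where $a(\eta,\zeta,e)$ is deterministic, smooth and supported in $\{\frac12\le|\eta|\le2,\ |\zeta|\le4\}$, with each derivative bounded independently of $j,k,T$. The term is applied componentwise to vectors and matrices. The operators $2^{-j}\nabla_y$ and $2^{-k}\nabla_e$ preserve the type.

Each value $F(y,e)$ equals $\nu(\phi)$ for a function $\phi$, which we call an {\it atom}. Atoms satisfy
\be
\|\phi\|_1\le C,\qquad[\phi]\le C2^{(j-k)\gamma},\qquad\sum_m\frac{|\hat\phi(m)|^2}{(1+|m|)^{N/\a}}\le C2^{j\beta-k(d-1)}.\label{atom}
\ee
Indeed, by Poisson summation $\phi$ is a translate of the periodization of a function bounded by
$$C2^{j+(j-k)(d-1)}(1+2^j|x\cdot e|)^{-2}(1+2^{j-k}|x|)^{-d-1}.$$
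So $|\phi|$ has integral at most $C\min\{1,(2^{j-k}\rho)^{d-1}\}$ over any ball of radius $\rho$, and
$$[\phi]\le C\int_0^1\rho^{-\beta-1}\min\{1,(2^{j-k}\rho)^{d-1}\}\,d\rho.$$
As $\beta<d-1$, this gives the first two bounds. The third holds because $\phi$ has at most $C2^{j+(j-k)(d-1)}$ non-zero coefficients, all bounded and all with $|m|\asymp2^j$.

\begin{lem}\label{square}
Let $k\le J$ and let $F_j$ be of type $(j,k)$ for $k\le j\le J$.

\noindent(i) If $k=0$, then $\E\sup|F_j|\le C((j+1)2^{j\gamma}/T)^{1/2}$.

\noindent(ii) Let $F_j^*(x)=2^{k-j}\sup\{|F_j(y,e)|:\dist(y,x)\le\sqrt d\,2^{-j},\ |e|=1\}$. If $\beta=2$, then with probability at least $1-T^{-2}$,
$$\sum_jF_j^*(x)^2\le C2^{-k/2}L/T\qquad\mbox{for all }x\in\T^d.$$
\end{lem}
\pf Cover the domain of $F_j$ by patches $\Pi$, each the product of a dyadic cube of side $2^{-j}$ and one of $C2^{k(d-1)}$ coordinate cubes of side about $2^{-k}$ on the sphere. The supremum of a smooth function on a unit cube is at most the sum of the $L^1$ norms of finitely many of its derivatives. After rescaling, this gives $\sup_\Pi|F_j|\le C\int|\nu(\phi)|\,d\pi(\phi)$ for a deterministic probability measure $\pi$ on atoms. By Jensen's inequality and summation over signs, for any $n$ indices $j$, patches $\Pi_j$ and numbers $\lambda_j\ge0$,
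\be
\E\exp\Big(\sum_j\lambda_j\sup_{\Pi_j}|F_j|\Big)\le2^n\sup\E\exp\Big(C\sum_j\lambda_j\nu(\phi_j)\Big),\label{jensen}
\ee
where the last supremum is over atoms $\phi_j$ of type $(j,k)$.

(i) Take a single index and $\lambda_j=c((j+1)T2^{-j\gamma})^{1/2}$. By Lemma \ref{bern} and (\ref{atom}), the right side of (\ref{jensen}) is at most $e^{C(j+1)}$. Sum over the $C2^{jd}$ patches and use Jensen's inequality again.

(ii) Here $d=2+N/\a>3$, so $d\ge4$. Let $\sum_ja_j^2=1$, and take $\lambda_j=\lambda|a_j|2^{k-j}$ with $\lambda=c2^{k/3}(TL)^{1/2}$. Apply Lemma \ref{bern} to the functions $C\lambda_j\phi_j/T$. By (\ref{atom}) and $2^J\le(T/L)^{1/2}$,
$$P\le C(\lambda/T)2^{J-k}\le Cc\,2^{-2k/3},\qquad I\le C(\lambda/T)^2\sum_{i\le j}|a_ia_j|2^{i-j}\le C(\lambda/T)^2.$$
The spectra of the $\phi_j$ have bounded overlap, so the Fourier sum is at most $C(\lambda/T)^22^{-k(d-3)}$. Hence, for $c$ small, (\ref{jensen}) is at most $e^{CL}$.

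At most $e^{C(k+1)L}$ sequences $(\Pi_j)$ occur in evaluating the sequences $(F_j^*(x))$ for $x\in\T^d$. The Euclidean norm is determined to within a factor $2$ by $5^{J+1}$ unit vectors $(a_j)$. So Markov's inequality and a union bound give $(\sum_jF_j^*(x)^2)^{1/2}\le C(k+1)L/\lambda$ for all $x$, with the required probability. Finally, $(k+1)2^{-k/3}\le C2^{-k/4}$. \qed

Fix a smooth radial $\chi$ on $\R^d$, equal to $1$ on $B(0,1)$ and to $0$ off $B(0,2)$. Let $\nu_j$ be obtained from $\nu$ by the Fourier multiplier $\chi_j(m)=\chi(2^{-j}m)-\chi(2^{1-j}m)$, so that $\nu=\sum_{j\ge0}\nu_j$. Let $\Gamma$ be the operator with multiplier $m/(2\pi i|m|^2)$, a right inverse of the divergence on functions of mean zero.

\begin{prop}\label{field}
There is a smooth random vector field $\Xi$ on $\T^d$ such that $\dv\Xi=\sum_{j\le J}\nu_j$ and $\E\min\{\|\Xi\|_\infty,1\}\le Cr$.
\end{prop}
\pf If $\beta\ne2$ take $\Xi=\sum_{j\le J}\Gamma\nu_j$. As $2^j\Gamma\nu_j$ is of type $(j,0)$, Lemma \ref{square}(i) gives
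$$\E\|\Xi\|_\infty\le CT^{-1/2}\sum_{j\le J}(j+1)^{1/2}2^{j(\gamma/2-1)}\le Cr.$$

Let $\beta=2$. We first construct divergence-free fields that cancel most of a prescribed component of $\Gamma\nu_j$. Split $\chi_j=\sum_{k=0}^j\chi_{j,k}$, where
$$\chi_{j,k}=\chi_j(m)\big(\chi(2^{k-j-1}m')-\chi(2^{k-j}m')\big)\quad(k<j),\qquad\chi_{j,j}=\chi_j(m)\chi(m'/2).$$
Let $\Gamma_{j,k}(y,e)$ and, for $k<j$, $\Theta_{j,k}(y,e)$ and $A_{j,k}(y,e)$ be obtained from $\nu$ by the respective multipliers
$$\frac{\chi_{j,k}}{2\pi i}\frac m{|m|^2},\qquad b=\frac{\chi_{j,k}}{2\pi i}\Big(\frac{m'}{|m'|^2}-\frac m{|m|^2}\Big),\qquad\frac{b\otimes m-m\otimes b}{2\pi i|m|^2}.$$
Set $\Theta_{j,j}=A_{j,j}=0$. The matrix $A_{j,k}$ is antisymmetric. Since $b\cdot m=0$ and $e\cdot m'=0$,
\be
\Theta_{j,k}=\dv A_{j,k},\qquad e\cdot\Theta_{j,k}=-e\cdot\Gamma_{j,k}\quad(k<j),\qquad\sum_{k\le j}\Gamma_{j,k}=\Gamma\nu_j.\label{cancel}
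\ee
The fields $2^j\Gamma_{j,k}$, $2^{j-k}\Theta_{j,k}$ and $2^{2j-k}A_{j,k}$ are of type $(j,k)$. Omitting their subscripts, let $g_{j,k}(x)$ be the supremum over $e$ and $\dist(y,x)\le\sqrt d\,2^{-j}$ of
$$2^k|\Gamma|+2^{-j}|\nabla_y\Gamma|+|\nabla_e\Gamma|+|\Theta|+2^{-j}|\nabla_y\Theta|+2^{j-k}(|A|+|\nabla_eA|).$$
By Lemma \ref{square}(ii) there is $\rho=C(L/T)^{1/2}\le Cr$ such that, with probability at least $1-1/T$,
\be
\sum_{j\le J}g_{j,k}(x)^2\le2^{-k/2}\rho^2\qquad\mbox{for all }k\mbox{ and }x.\label{gsum}
\ee
It suffices to construct $\Xi$ with $\|\Xi\|_\infty\le C\rho$ on this event.

For $v\in\R^d$ put $\Theta_{j,k}^v=\min\{1,|v|/\rho\}\,\Theta_{j,k}(\cdot,v/|v|)$, and define $A^v_{j,k}$ in the same way. For each $i\ge1$ take a smooth partition of unity $(\zeta_{i,z})$ indexed by $z\in2^{-i}\Z^d/\Z^d$, with $\zeta_{i,z}$ supported within $\sqrt d\,2^{-i}$ of $z$ and $|\nabla\zeta_{i,z}|\le C2^i$. Starting from $U_0=0$, define $U_{j+1}=U_j+Z_j$ and $R_j$ by
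$$Z_j=\Gamma\nu_j+\sum_{k<j}\sum_z\zeta_{j-k,z}\,\Theta_{j,k}^{U_{j-k}(z)},\qquad R_j=\sum_{k<j}\sum_zA_{j,k}^{U_{j-k}(z)}\,\nabla\zeta_{j-k,z}.$$
Then $Z_j+R_j-\Gamma\nu_j$ is the divergence of an antisymmetric matrix, so it is divergence-free. Thus $\Xi=U_{J+1}+\sum_{j\le J}R_j$ has the required divergence.

Fix $x$, and write $g_{j,k}=g_{j,k}(x)$ and $g_j=\sum_kg_{j,k}$, so that $\sum_jg_j^2\le C\rho^2$. Within $\sqrt d\,2^{-j}$ of $x$ we have $|Z_j|+2^{-j}|\nabla Z_j|\le Cg_j$. So whenever $x$ is in the support of $\zeta_{j-k,z}$,
\be
|U_{j-k}(z)-U_j(x)|\le C\omega_{j,k},\qquad\mbox{where }\ \omega_{j,k}=\sum_{i<j}\min\{1,2^{i-j+k}\}g_i.\label{lag}
\ee
Young's convolution inequality gives $\sum_j\omega_{j,k}^2\le C(k+1)^2\rho^2$. Hence, by (\ref{gsum}) and the Cauchy--Schwarz inequality,
\be
\sum_{j,k}\omega_{j,k}g_{j,k}\le C\rho^2.\label{errors}
\ee

The map $v\mapsto A^v_{j,k}(x)$ has Lipschitz constant at most $C2^{k-j}g_{j,k}/\rho$, and $\sum_z\nabla\zeta_{j-k,z}=0$. So (\ref{lag}) and (\ref{errors}) give $\sum_j|R_j(x)|\le C\rho$.

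By (\ref{cancel}), the map $v\mapsto v\cdot\Theta^v_{j,k}(x)$ has Lipschitz constant at most $Cg_{j,k}$. Therefore $|U\cdot\Theta^v_{j,k}(x)-U\cdot\Theta^U_{j,k}(x)|\le Cg_{j,k}|U-v|$ for all $U,v$. If $U=U_j(x)$ has $|U|\ge\rho$, it follows from (\ref{cancel}), (\ref{gsum}) and (\ref{lag}) that
$$U\cdot Z_j(x)\le U\cdot\Gamma_{j,j}(x,U/|U|)+C\sum_k\omega_{j,k}g_{j,k}\le2^{-j}\rho|U|+C\sum_k\omega_{j,k}g_{j,k}.$$
Let $U^*=\max_j|U_j(x)|$, and suppose that $U^*\ge\rho$. Just after the last index before the maximum at which $|U_j(x)|<\rho$, the norm is at most $C\rho$. Summing $|U_{j+1}|^2-|U_j|^2=2U_j\cdot Z_j+|Z_j|^2$ from there and using (\ref{errors}) gives $(U^*)^2\le C\rho^2+4\rho U^*$. Hence $U^*\le C\rho$. \qed

\section{Proofs of main results}

We treat the cover time first. Let $\eps=e^{-\a L}$, let $s_L$ be the level with $\Delta\le L-s_L<2\Delta$, and let $H_x$ be the event that $\dist(x,X(D))\le\eps$.

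Given $\F_s$, on $G_s$, the results of Section 4 apply by {\bf(D2)} with
$$f(t)=e^{\a s}(X_s(e^{-s}t)-x),\qquad\Lambda=e^{\a s}\Z^d,\qquad v=L-s,$$
where $f$ is extended from $e^sD$ to an $L$-Lipschitz map on $\R^N$. The point $x$ may be $\F_s$-measurable. Under this rescaling $H_x=H(e^sD)$ and $w(e^sD)=e^{-\a\beta s}\ell_s(x)$. If $\beta=0$, the variable $\xi_{e^sD}$ of Proposition \ref{step} is $\ell_{s+\Delta}(x)$.

Two further results are needed in the critical dimension.

\begin{prop}\label{iterate}
Let $\beta=0$ and $\kappa'>\kappa$. For large $L$, every level $s<s_L$ and every $x$,
\begin{align}
\P(G\setminus H_x\,|\,\F_0)&\le C\exp\big(-\ell_0(x)/(\kappa'L)\big),\label{miss}\\
\P(G\cap H_x\,|\,\F_s)&\le CL^{1/5}\ell_s(x)/(s_L-s)+O_*.\label{reach}
\end{align}
\end{prop}
\pf Write $\ell_s=\ell_s(x)$ and $y=L^{1/5}$. First work at level $s_L$, on $G_{s_L}$. Let $\phi$ be the indicator of $\Lambda+B(0,e^{-\a v})$ divided by the volume of that ball, and take $u=\infty$. Then $[\phi]\le C\Delta$, and $\xi=\xi_{e^{s_L}D}(\phi)$ has mean $(1+o(1))\ell_{s_L}+O_*$ by (\ref{harnack}). Since $\xi=0$ off $H_x$, (\ref{crude}) with $\theta=-2/y$ gives
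$$\P(H_x^c\,|\,\F_{s_L})\le2e^{-\ell_{s_L}/y}.$$
In the other direction, Proposition \ref{hit}(i) gives
$$\P(H_x\,|\,\F_{s_L})\le C\min\{1,\ell_{s_L}\}+O_*\le Cy(1-e^{-\ell_{s_L}/y})+O_*.$$

For a constant $k>0$ put $y_s=y+k(s_L-s)$. As $\Delta=o(y)$,
$$-1/y_s=-1/y_{s+\Delta}+(k+o(1))\Delta/y_{s+\Delta}^2.$$
By Proposition \ref{step}, on $G_s$ the expectation $\E(e^{-\ell_{s+\Delta}/y_{s+\Delta}}\,|\,\F_s)$ is at most $(1+O_*)e^{-\ell_s/y_s}$ if $k>\kappa$, and at least $e^{-\ell_s/y_s}-O_*$ if $k<\kappa$. Replace $G$ by the larger event $\bigcap_{s\le s_L}G_s$ and condition successively on the levels below $s_L$. Taking $\kappa<k<\kappa'$ gives (\ref{miss}), and taking $k=\kappa/2$ gives (\ref{reach}). \qed

\begin{lem}\label{descent}
Let $\beta=0$ and $0<b<b'$, and put $h_s=(\ell_s/\kappa)^{1/2}$. Let $L$ be large and let $s\le L$ be a level. Suppose that $G_s$ occurs, that $L^{1/4}\le h_s(x)\le L^2$ and that $|z|\le L^{-3}e^{-\a s}$. Then there is an event $A(x,z)$, determined by $\F_s$ and the restriction of $Y_{s,s+\Delta}$ to $D_s(x)$, such that
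$$\P(A(x,z)\,|\,\F_s)\ge e^{-b'^2\Delta},\qquad h_{s+\Delta}(x+z)\le h_s(x)-b\Delta\ \mbox{ on }A(x,z)\cap G.$$
\end{lem}
\pf Let $w$ and $\xi$ be the contributions of $D_s(x)$ to the integrals $\ell_s(x+z)$ and $\ell_{s+\Delta}(x+z)$. By (\ref{harnack}), $(w/\kappa)^{1/2}=h_s(x)+O(1)$. Put $\zeta=(\xi-w)/(2\Delta\sqrt{\kappa w})$. For each real $\lambda$, Proposition \ref{step} applies with $\theta=\lambda/(2\sqrt{\kappa w})=O(L^{-1/4})$ and gives
$$\Delta^{-1}\log\E(e^{\lambda\Delta\zeta}\,|\,\F_s)\to\lambda^2/4.$$
Fix $b''\in(b,b')$ and let $A(x,z)=\{\zeta<-b''\}$. By the G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ}, the displayed convergence implies that $\Delta^{-1}\log\P(A(x,z)\,|\,\F_s)\to-b''^2$. This holds along every sequence of admissible data with $L\to\infty$, so it holds uniformly.

On $A(x,z)$, concavity gives $(\xi/\kappa)^{1/2}\le(w/\kappa)^{1/2}-b''\Delta$. On $G$, Lemma \ref{local}(ii) gives $\ell_{s+\Delta}(x+z)=\xi+O_*$. \qed

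\noindent{\it Proof of Theorem \ref{cover}.}
Put $t(L)=\kappa NL^2$ in case (i) and $t(L)=\a dL\eps^{-\beta}/c_*$ in case (ii). We must show that $\tau(e^{-\a L})\sim t(L)$. Given $a>0$, take $D$ of integer side with $T\sim a\,t(L)$. We bound
$$\P\{\tau((1+1/L)\eps)>T\}\ \mbox{ for }a>1,\qquad\P\{\tau(\eps)<T\}\ \mbox{ for }a<1,$$
by $CL^{-3/10}$ in case (i) and by $Ce^{-cL}$ in case (ii). The Borel--Cantelli lemma then applies along $L=(1+\eta)^n$ or $L=\eta n$ respectively, for any $\eta>0$, and the monotonicity of $\tau$ completes the argument. Below, $\delta>0$ is small in terms of $a$.

\smallskip
(i) Let $a>1$. By Lemma \ref{flat}, $\inf\ell_0\ge(1-\delta)T$ with probability $1-O(1/L)$. On this event (\ref{miss}), with $\kappa'$ close to $\kappa$, gives $\P(G\setminus H_x\,|\,\F_0)\le Ce^{-(N+\delta)L}$. Summing over an $\eps/L$-net of $CL^de^{NL}$ points gives the required bound.

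Let $a<1$ and choose $\sqrt{aN}<b<b'<\sqrt N$. For levels $s\ge2\Delta$ we construct $\F_s$-measurable $s$-separated sets $\Sigma_s$ such that
\be
\#\Sigma_s\ge e^{N\Delta},\qquad h_s\le(1-\delta)bL-b(s-2\Delta)\ \mbox{ on }\Sigma_s.\label{pop}
\ee
Lemma \ref{local}(iii) provides $\Sigma_{2\Delta}$. The construction is abandoned if $G_s$ or (\ref{pop}) fails. It stops successfully if some $x\in\Sigma_s$ has $h_s(x)<L^{1/4}$. Otherwise let $Z$ be the set of points of $L^2e^{-\a(s+\Delta)}\Z^d$ in $B(0,L^{-3}e^{-\a s})$, so that $\#Z\asymp L^{-5d}e^{N\Delta}$, and put
$$\Sigma_{s+\Delta}=\{x+z:\ x\in\Sigma_s,\ z\in Z,\ A(x,z)\mbox{ occurs}\}.$$
This set is $(s+\Delta)$-separated. For fixed $z$ the events $A(x,z)$, $x\in\Sigma_s$, are conditionally independent by Lemma \ref{local}(i). By Chernoff's bound, at least $\frac12e^{-b'^2\Delta}\#\Sigma_s$ of them occur, except with probability at most $\exp(-\frac18e^{(N-b'^2)\Delta})=O_*$. If this happens for all $z\in Z$, then $\#\Sigma_{s+\Delta}\ge\#\Sigma_s$. On $G$ the second part of (\ref{pop}) is also preserved, by Lemma \ref{descent}.

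Since $h_s\ge0$, with probability $1-O_*$ the construction stops successfully at a level $s\le(1-\delta)L+2\Delta$. This level is a stopping time, and it comes with an $\F_s$-measurable point $x$ such that $\ell_s(x)\le\kappa L^{1/2}$. By (\ref{reach}), $H_x$ then occurs with probability at most $CL^{1/5+1/2-1}=CL^{-3/10}$. If it does not occur, then $\tau(\eps)\ge T$.

\smallskip
(ii) Let $a>1$. With probability $1-O(T^{-1/2})$, $G_0$ occurs and $\inf\ell_0\ge(1-\delta)T$. Pack $D$ with cubes of a large fixed side, separated by gaps of width $1$. As $p_0\le C$, for every $x$ these cubes have total weight $w$ at least $(1-2\delta)T$. By {\bf(D1)} and Proposition \ref{hit}(ii), applied with $s=0$ and $v=L$,
$$\P(H_x^c\,|\,\F_0)\le\exp\big(-(1-3\delta)c_*\eps^\beta T\big)\le e^{-(1+\delta)\a dL}.$$
Now sum over an $\eps/L$-net of $CL^de^{\a dL}$ points.

Let $a<1$ and $s=s_L$, and condition on $\F_s$, on $G_s$. Lemma \ref{local}(iii) gives an $s$-separated set of $e^{(\a d-o(1))L}$ points $x$ with $\ell_s(x)\le(1+\delta)T$. For such an $x$ consider the events $H(Q)$, where $Q$ runs over the unit mesh cubes of $e^sD_s(x)$. By Proposition \ref{hit}(i) their probabilities are uniformly $o(1)$, and have sum at most
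$$(c_*+o(1))\eps^\beta\ell_s(x)+O_*\le(1-3\delta)\a dL.$$
Each is independent of the family of all but $3^N$ of them. The Lov\'asz local lemma \cite[Lemma 5.1.1]{AS}, with weights $(1+\delta)\P(H(Q))$, shows that none of them occurs with probability at least
$$\prod_Q\big(1-(1+\delta)\P(H(Q))\big)\ge e^{-(1-\delta)\a dL}.$$
By Lemma \ref{local}(i) these trials are independent for different $x$, so with probability $1-O_*$ one of them succeeds. On $G$, Lemma \ref{local}(ii) then shows that $H_x$ fails for this $x$.

\smallskip
(iii) When $N>\a d$, Pitt \cite{Pi} proved that $X$ has continuous local times, so $X([0,1]^N)$ has interior points almost surely. By self-similarity, $X(D_T)\subseteq\R^d$ contains a translate of $[0,1]^d$ with probability tending to $1$ as $T\to\infty$. \qed

\noindent{\it Proof of Theorem \ref{wass}.}
We return to the notation of Section 5. Let $\vartheta$ be a fixed smooth probability density on the unit ball, rescaled to $B(0,r)$, and let $q=\mu_T*\vartheta$. Then $W_\infty(\mu_T,q\Leb)\le r$.

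Since $[\vartheta]\le Cr^{-\gamma}$, Lemma \ref{bern} applied to translates of $\pm cr^\gamma\vartheta$ gives
$$\P\{|\nu*\vartheta(y)|>\tfrac18\}\le2e^{-cTr^\gamma}\le2T^{-cC_0}.$$
The function $\nu*\vartheta$ is $Cr^{-d-1}$-Lipschitz. So for $C_0$ large, a union bound over a net, together with Lemma \ref{flat}, shows that
$$\|\nu*\vartheta\|_\infty\le\tfrac14\qquad\mbox{and}\qquad\|\ell_0/T-1\|_\infty\le\tfrac14$$
with probability $1-O(T^{-1/2})$. As $W_\infty\le\sqrt d$, we may restrict attention to this event, on which $q\ge\frac12$. Put
$$\Xi'=\Xi*\vartheta+\Gamma\big((\ell_0/T-1)*\vartheta\big)+\sum_{j>J}\Gamma(\nu_j*\vartheta),$$
with $\Xi$ as in Proposition \ref{field}. This field is smooth and $\dv\Xi'=q-1$. The multiplier $\chi_j(m)m/|m|^2$ has a kernel of $L^1$ norm at most $C2^{-j}$, so
$$\|\Xi'\|_\infty\le\|\Xi\|_\infty+C\|\ell_0/T-1\|_\infty+Cr.$$
Following Moser \cite{Mo}, let $q_t=(1-t)q+t$. Then $\partial_tq_t+\dv\Xi'=0$, so the flow of $\Xi'/q_t$ for $0\le t\le1$ carries $q\Leb$ to $\Leb$. It moves no point further than $2\|\Xi'\|_\infty$. Proposition \ref{field} and Lemma \ref{flat} now give $\E\,W_\infty(\mu_T,\Leb)\le Cr$, which is the upper bound.

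If $\tau(\eps)>T$, then $W_\infty(\mu_T,\Leb)\ge\eps$. So for $\beta\ge2$ the lower bound follows from Theorem \ref{cover}(ii) with $\eps=c(\log T/T)^{1/\beta}$.

For $\beta<2$ fix $m\in\Z^d$ with $|m|=1$. Since $\hat\nu(m)=\hat\mu_T(m)-\E(\hat\mu_T(m)\,|\,\F_0)$,
$$\E|\hat\nu(m)|^2=T^{-2}\int_D\int_De^{-2\pi^2|t-t'|^{2\a}}\big(1-e^{-2\pi^2(2\sigma^2-V(t-t'))}\big)\,dt\,dt'\ge c/T.$$
Lemma \ref{bern}, applied to $\pm cT^{-1/2}\cos(2\pi m\cdot x)$ and to the corresponding sines, gives $\E|\hat\nu(m)|^4\le CT^{-2}$. By H\"older's inequality,
$$cT^{-1/2}\le\E|\hat\nu(m)|\le2\E|\hat\mu_T(m)|\le4\pi\,\E\,W_\infty(\mu_T,\Leb).$$
\qed

\section{Further remarks}
We end with some questions that remain open.
\begin{itemize}
\item[1.] Theorem \ref{cover} gives only the leading term. By analogy with \cite{BK,DRZ}, in the critical dimension one expects a correction of order $\log\log(1/\eps)$ to $\sqrt{\tau(\eps)}$, followed by a limit law. Our steps of length $\Delta$ are too coarse to detect these.
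\item[2.] For Brownian motion, $c_*$ is the Newtonian capacity of the unit ball, suitably normalized. We know no closed formula for $c_*$ in any other case with $\beta>0$.
\item[3.] We do not know whether $\E\,W_\infty(\mu_T,\Leb)$, divided by the rate in Theorem \ref{wass}, converges.
\end{itemize}

\begin{thebibliography}{99}
\bibitem{AS} N. Alon and J.H. Spencer, {\it The Probabilistic Method}, 3rd ed., Wiley, 2008.
\bibitem{BK} D. Belius and N. Kistler, The subleading order of two dimensional cover times, {\it Probab. Theory Related Fields} {\bf167} (2017), 461--552.
\bibitem{DPR} A. Dembo, Y. Peres and J. Rosen, Brownian motion on compact manifolds: cover time and late points, {\it Electron. J. Probab.} {\bf8} (2003), no. 15.
\bibitem{DPRZ} A. Dembo, Y. Peres, J. Rosen and O. Zeitouni, Cover times for Brownian motion and random walks in two dimensions, {\it Ann. of Math.} {\bf160} (2004), 433--464.
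\bibitem{DRZ} A. Dembo, J. Rosen and O. Zeitouni, Limit law for Brownian cover time of the two dimensional torus, arXiv:2610.03555.
\bibitem{DZ} A. Dembo and O. Zeitouni, {\it Large Deviations Techniques and Applications}, 2nd ed., Springer, 1998.
\bibitem{FX} K. Falconer and Y. Xiao, Generalized dimensions of images of measures under Gaussian processes, {\it Adv. Math.} {\bf252} (2014), 492--517.
\bibitem{HLX} Y. Hakiki, C.Y. Lee and Y. Xiao, Polarity of points for Gaussian random fields in critical dimension, arXiv:2604.08129.
\bibitem{HMT} M. Huesmann, F. Mattesini and D. Trevisan, Wasserstein asymptotics for the empirical measure of fractional Brownian motion on a flat torus, {\it Stochastic Process. Appl.} {\bf155} (2023), 1--26; arXiv:2205.01025.
\bibitem{Ko} N. K\^ono, Kallianpur--Robbins law for fractional Brownian motion, in {\it Probability Theory and Mathematical Statistics (Tokyo, 1995)}, World Scientific, 1996, 229--236.
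\bibitem{LS} T. Leighton and P. Shor, Tight bounds for minimax grid matching with applications to the average case analysis of algorithms, {\it Combinatorica} {\bf9} (1989), 161--187.
\bibitem{Mo} J. Moser, On the volume elements on a manifold, {\it Trans. Amer. Math. Soc.} {\bf120} (1965), 286--294.
\bibitem{Pi} L.D. Pitt, Local times for Gaussian vector fields, {\it Indiana Univ. Math. J.} {\bf27} (1978), 309--330.
\bibitem{Ta} M. Talagrand, Multiple points of trajectories of multiparameter fractional Brownian motion, {\it Probab. Theory Related Fields} {\bf112} (1998), 545--563.
\bibitem{Uc} A. Uchiyama, A constructive proof of the Fefferman--Stein decomposition of BMO$(\R^n)$, {\it Acta Math.} {\bf148} (1982), 215--241.
\bibitem{Xi} Y. Xiao, H\"older conditions for the local times and the Hausdorff measure of the level sets of Gaussian random fields, {\it Probab. Theory Related Fields} {\bf109} (1997), 129--157.
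\end{thebibliography}

\end{document}
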